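# Approximate Arborescence Packing in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a $(1+\varepsilon)$-approximate maximum fractional packing of arborescences in a directed multigraph in time $m^{1+o(1)}/\varepsilon^3$, independently of its connectivity. With capacities, the running time matches the worst-case size of an explicit packing up to a factor $m^{o(1)}/\varepsilon^{O(1)}$. The best previous almost-linear algorithm had approximation ratio $n^{o(1)}$. Our method extends Quanrud's shrink-wrapping from cuts to the dual potentials of minimum-cost flows. It also gives a deterministic almost-linear algorithm for exact directed minimum cut.

## 1. Introduction

Let $G=(V,E)$ be a directed multigraph with $n$ vertices, $m$ edges, a root $r$, and positive integer capacities $c_e\le m^{O(1)}$. An *arborescence* is a spanning tree directed away from $r$. Let $\lambda\ge1$ be the minimum capacity entering a nonempty subset of $V-r$.

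Edmonds [Edm73] proved that there are $\lambda$ arborescences that together use each edge $e$ at most $c_e$ times. Hence $\lambda$ is also the maximum value of a fractional packing. We write $\hat O(\cdot)$ to hide factors $m^{o(1)}$.

**Previous results.**

- For unit capacities, exact packings take time $O(\lambda^2n^2)$ [Gab95] or $\tilde O(m\,\mathrm{poly}(\lambda))$ [BHKP08]. Zhou [Zho26] solves the minimum-cost version in time $\tilde O(\lambda m+\lambda^4n)$.
- Multiplicative weights give a $(1+\varepsilon)$-approximate fractional packing in time $\tilde O(m\lambda)$ for fixed $\varepsilon$; see [CLN+21].
- In almost-linear time, Jiang, Long, Saranurak and Wang [JLSW25] pack $\lambda$ arborescences with congestion $n^{o(1)}$. They leave open whether the techniques of Quanrud [Qua25] and Mosenzon [Mos25] yield anything for packing.
- Fleischmann, Li, Saranurak and Wang [FLSW26] compute $\lambda$ in randomized almost-linear time. They bypass packing by sampling single arborescences, at cost $m^{1+o(1)}$ each. They pose almost-linear "exact or $(1+\varepsilon)$-approximate fractional arborescence packing" as an open problem.

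We solve the $(1+\varepsilon)$-approximate problem.

**Theorem 1.** For $1/m\le\varepsilon\le1$, a randomized algorithm running in time $\hat O((m+n\lambda)/\varepsilon^3)$ outputs $b\lambda$ arborescences, where $b=O(\varepsilon^{-2}\log m)$. With high probability, each edge $e$ lies in at most $(1+\varepsilon)bc_e$ of them.

Equal weights on these trees give a fractional packing of value $\lambda/(1+\varepsilon)$.

For unit capacities, $(n-1)\lambda\le m$, so the time is $m^{1+o(1)}/\varepsilon^3$. Sampling $\lambda$ of the trees gives $\lambda$ arborescences with congestion $O(\log m/\log\log m)$, by a Chernoff bound.

With capacities, the term $n\lambda$ is unavoidable for explicit output. Take $\lambda$ parallel unit edges out of $r$, followed by a path of edges of capacity $\lambda$. Every packing of value $\lambda/2$ then has at least $\lambda/2$ distinct trees. When $\lambda>m/\varepsilon$, rounding capacities down to multiples of $\varepsilon\lambda/m$ reduces fractional packing to the case $\lambda\le m/\varepsilon$.

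Our tools also derandomize the main result of [FLSW26]. To our knowledge, the best previous deterministic bounds were $\tilde O(mn)$ [HO94] and $\tilde O(m\lambda)$ [Gab95].

**Theorem 2.** An exact minimum rooted or global edge cut of a digraph with polynomially bounded integer capacities can be computed deterministically in time $m^{1+o(1)}$.

We do not obtain exact or edge-disjoint packings in almost-linear time.

**Approach.** Multiplicative weights are slow here because a single cheapest arborescence overloads its edges by a factor of up to $\lambda$. We replace it with a nearly cheap enough arborescence that is well spread.

**Theorem 3.** Let $\ell_e\le m^{O(1)}$ be nonnegative integer costs, and let $1/\delta$ be an integer between $2$ and $m^{O(1)}$. Put $\Phi=\sum_e c_e\ell_e/\lambda$. After $\hat O(m)$ preprocessing, we can draw independent arborescences $A$, in time $\hat O(n)$ each, such that
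$$\ell(A)\le \frac{\Phi}{1-\delta}\ \text{ always},\qquad \Pr[e\in A]\le \hat O\Big(\frac{c_e}{\delta\lambda}\Big).$$

The proof is a capacitated version of the primal–dual algorithm for minimum-cost arborescences [Edm67]. We raise potentials until the zero-cost edges have rooted connectivity $\Omega(\delta\lambda)$. To raise many potentials at once, we use *shrink-wrapping* [Qua25]; see also [CMT25, Mos25]. One flow for a set of terminals confines the solutions for all its subsets to a region. Auxiliary root edges force that region to have size proportional to the number of terminals.

Three new ingredients make this work:

- a way to trade the auxiliary edges for a small set of terminals (Section 3);
- shrink-wrapping for potentials (Section 4);
- a repricing operation that replaces contraction (Section 5).

## 2. Preliminaries

All capacities and demands below are polynomially bounded rationals with a polynomially bounded common denominator. We scale them to integers when computing flows. Write $z^+=\max(z,0)$.

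We use the following known algorithms.

- Maximum flows, minimum cuts and minimum-cost flows take deterministic almost-linear time [CKL+22, BCK+23].
- Integral optimal dual potentials follow from one shortest-path computation in the residual graph, in randomized near-linear time [BNW22]. So linear objectives can be minimized over integer difference constraints in almost-linear time.
- Minimum-cost arborescences take near-linear time [GGST86].

In a *network*, each edge $e$ has a capacity $c_e$, one head $h_e\ne r$, and a *set* of tails. An *arc* is a pair $(u,e)$ with $u$ a tail of $e$, and it leads from $u$ to $h_e$. The size of a network is its number of vertices and arcs.

An edge *enters* $X$ if its head is in $X$ and some tail is not. Let $\rho(X)$ be the total capacity entering $X$. The network is *$\kappa$-connected* if $\rho(X)\ge\kappa$ for all nonempty $X\subseteq V-r$.

We also need a directed expander hierarchy. Suppose the edges of an ordinary digraph have levels in $\{1,\dots,L\}$. For $0\le i\le L$, a *level-$i$ cluster* is a strongly connected component of the edges of level at most $i$. Clusters of different levels count as distinct, and they form a forest under containment.

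For a level-$i$ cluster $C$, let $F_C$ be the set of level-$i$ edges with both ends in $C$. Let $d_C(X)$ be the capacity of the edges of $F_C$ with head in $X$. Let $\mathrm{out}(X)$ be the capacity leaving $X$.

**Lemma 4.** In deterministic almost-linear time one can assign levels, with $L=O(\log m)$, so that every vertex set $X$ satisfies
$$\sum_C\min\{d_C(X),\,d_C(V\setminus X)\}\le m^{o(1)}\,\mathrm{out}(X).$$

A randomized version, which suffices for Theorem 1, follows from the hierarchy in [JLSW25], based on [FLL25]. We prove the deterministic version in Section 9.

## 3. A few sources condition a network

**Lemma 5.** There is an integer $\Gamma=m^{o(1)}$ with the following property. Given a $\kappa$-connected network of size $M\le m^{O(1)}$ and weights $w\ge0$ on $V-r$, we can find deterministically, in time $\hat O(M)$, a set $T\subseteq V-r$ such that
$$|T|\le w(V-r)/\kappa\qquad\text{and}\qquad w(X)\le\Gamma\rho(X)\ \text{ for all }X\subseteq V\setminus(T+r).$$

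The existence of such a set is suggested by a theorem of Lovász on local connectivities [Lov73]. Our construction adds stars to a hierarchy, as in [BBL+25].

*Proof.* **Reduction to digraphs.** Replace each edge $e$ that has a tail by a node of weight $0$. Give this node an edge of capacity $c_e$ to $h_e$, and an edge of capacity $\kappa$ from each tail.

This digraph is $\kappa$-connected. Indeed, a nonempty set entered by no tail edge contains a nonempty set $X$ of original vertices, and capacity at least $\rho(X)$ enters it.

Given a solution for the digraph, replace each new node in it by the corresponding head. If $X$ avoids the resulting set, add to $X$ the nodes of the edges lying wholly inside $X$. The enlarged set avoids the digraph solution and has in-capacity $\rho(X)$. So it suffices to treat digraphs.

Reverse all edges. Now $\mathrm{out}(X)\ge\kappa$ for every nonempty $X\subseteq V-r$, and no edge leaves $r$. We will route the mass $w$ to $r$ and a few other vertices. Apply Lemma 4 and put $\gamma=L+1$. We ignore the clusters $\{r\}$.

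**Hubs.** For a level-0 cluster $C=\{v\}$ put $s_C=v$. For every other cluster add a new *hub* $s_C$. For each $e\in F_C$, add edges $s_C\to h_e$ and $h_e\to s_C$ of capacity $4\gamma c_e$. Call the result $D^+$.

An *exit* of a level-$i$ cluster $C$ is an original edge with tail in $C$ that has level above $i$ or head outside $C$. Let $D_C$ consist of the original edges with tail in $C$ and the hub edges of $C$ and its subclusters, with all exits of $C$ redirected to a sink. For a fixed level, the graphs $D_C$ are edge-disjoint.

Compute a maximum flow $f_C$ from $s_C$ to the sink of $D_C$. A cut whose source side contains an original vertex has capacity at least $\kappa$. Any other cut contains all edges leaving $s_C$. Hence
$$|f_C|\ge\kappa\ \text{ at level }0,\qquad |f_C|\ge\min\{\kappa,\,4\gamma c(F_C)\}\ \text{ at higher levels}.\tag{1}$$

**Order.** List the clusters in postorder. Order sibling level-$i$ clusters topologically with respect to the edges of level at most $i$, treating all level-$L$ clusters as siblings. The *destination* of an edge $e$ is $C$ if $e\in F_C$ for some $C$. Otherwise it is the level-0 cluster $\{h_e\}$.

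If $e$ is an exit of $C'$, its destination comes after $C'$. When $e\in F_C$, this holds because $C'$ is a proper subcluster of $C$. Otherwise, let $i$ be the highest level at which the ends of $e$ lie in different clusters. Then $e$ has level at most $i$, and those two clusters are siblings. The tail's cluster comes first, and $C'$ is that cluster or one of its subclusters.

**Sweeps.** A *sweep* starts with mass on the original vertices and processes the clusters in order. Suppose $s_C$ holds mass $\mu$.

- If $\mu\le|f_C|$, send all of it.
- Otherwise keep $\lfloor\mu/\kappa\rfloor$ *tokens* of mass $\kappa$ at $s_C$, and send the remainder.

Sent mass follows a subflow of $f_C$. Mass crossing an exit $e$ continues to $s_{C''}$, where $C''$ is the destination of $e$. Mass reaching $r$ stays there. Only the amounts on the exits need to be computed.

An edge is an exit of at most $\gamma$ clusters, so a hub $s_C$ receives at most $\gamma c(F_C)$. A hub therefore keeps tokens only if $|f_C|<\gamma c(F_C)$. Call such a cluster *closed*. By (1), closed clusters have $|f_C|\ge\kappa$, so the remainder can always be sent. A sweep has congestion at most $2\gamma$ in $D^+$.

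**Moving tokens off hubs.** Run a main sweep starting from $w$. For every closed cluster $C$, also run a separate *trial sweep*. It sends $4\gamma^2c_e$ from $s_C$ to $h_e$ for each $e\in F_C$, and then processes only the proper subclusters of $C$. Mass stops if it crosses an exit of $C$ or returns to $s_C$.

The trial sweep is a flow in $D_C$ with congestion at most $2\gamma$. So at most $2\gamma|f_C|\le2\gamma^2c(F_C)$ leaves through exits. At most $\gamma c(F_C)$ returns to $s_C$. Thus the trial sweep leaves tokens of total mass at least $\gamma^2c(F_C)$ at lower levels.

Now process the levels from top to bottom. Each hub moves its tokens along a subflow of its trial sweep, to the positions of equally many trial tokens. There are enough of these. The hub $s_C$ receives mass at most $\gamma c(F_C)$ from the main sweep and from each ancestor, hence at most $\gamma^2c(F_C)$ in total.

At the end all tokens lie on original vertices. Let $T$ be the set of these vertices. Then $|T|\le w(V-r)/\kappa$, and we have routed $w$ to $T+r$ in $D^+$ with congestion at most $2\gamma^2$.

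Finally, let $X$ avoid $T+r$. Add to it the hubs with $d_C(X)>d_C(V\setminus X)$. All mass starting in $X$ must leave this set, so
$$w(X)\le2\gamma^2\Big(\mathrm{out}(X)+4\gamma\sum_C\min\{d_C(X),d_C(V\setminus X)\}\Big)\le m^{o(1)}\mathrm{out}(X).$$
The flows and sweeps take time $\hat O(M)$ per level. ∎

**Lemma 6.** Consider a $\kappa$-connected network with $N$ vertices and size $M$. After $\hat O(M)$ preprocessing, we can sample in time $\hat O(N)$ an edge set through which the root reaches every vertex. Each edge $e$ is included with probability $\hat O(c_e/\kappa)$.

*Proof.* Let $T_0=V-r$. Obtain $T_{j+1}$ from Lemma 5 with weight $\kappa/2$ on each vertex of $T_j$. Then $|T_{j+1}|\le|T_j|/2$, so the sets become empty after $O(\log N)$ steps.

By max-flow min-cut, there is a flow $g_j$ from $T_{j+1}+r$ that delivers $\kappa/2$ to each vertex of $T_j\setminus T_{j+1}$ and sends at most $\Gamma c_e$ through each edge $e$. Choose it acyclic, with no flow entering a source.

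To sample, walk backwards from every vertex of $T_j\setminus T_{j+1}$ to a source, choosing incoming arcs in proportion to $g_j$. By flow conservation, the expected number of walks through $e$ is $2g_j(e)/\kappa\le2\Gamma c_e/\kappa$. Take the union over all $j$. Downward induction on $j$ shows that $r$ reaches $T_j$.

We may stop a walk when it meets an earlier walk for the same $j$. This preserves reachability, only removes edges, and leaves $O(N)$ steps for each $j$. ∎

## 4. Shrink-wrapping potentials

Delete the edges of $G$ entering $r$. For each $v\ne r$ add a loop $o_v$ of capacity $\lambda$. Let $\mathrm{vol}(X)$ count the edges, including loops, with head in $X$. Thus $\mathrm{vol}(V-r)\le2m$.

A *pricing* gives every edge $e$ a set of tails and every arc a nonnegative integer price $\ell(u,e)$. Non-tails have price $\infty$. Heads and capacities never change, and we keep calling $o_v$ a loop when it acquires other tails. Initially, each edge of $G$ has its original tail and cost, and $o_v$ has tail $v$ at price $0$.

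A *tree* of a pricing is a set of arcs forming an arborescence. Arcs of price $0$ are *tight*. From now on, $\rho$ is the cut function of the network of tight arcs.

Fix a threshold $\kappa>0$, an integer $\Delta\ge1$, and auxiliary capacities $p_v\ge0$. Put $\hat\rho(X)=\rho(X)+p(X)$, which corresponds to adding edges $r\to v$ of capacity $p_v$. Trees never use these auxiliary edges.

A *potential* is a map $\pi:V\to\{0,\dots,\Delta\}$ with $\pi(r)=0$. Define
$$x_e(\pi)=\max_u\big(\pi(h_e)-\pi(u)-\ell(u,e)\big)^+,$$
$$\Psi_S(\pi)=\sum_ec_ex_e(\pi)+\sum_vp_v\pi(v)-\kappa\sum_{t\in S}\pi(t).$$

Each $x_e$ is submodular under pointwise minimum and maximum. To see this, write $x_e(\pi)=(\pi(h_e)-\mu(\pi))^+$, where $\mu(\pi)=\min_u(\pi(u)+\ell(u,e))$. The function $(a-b)^+$ is submodular and nonincreasing in $b$. Moreover,
$$\mu(\pi\wedge\pi')=\mu(\pi)\wedge\mu(\pi'),\qquad \mu(\pi\vee\pi')\ge\mu(\pi)\vee\mu(\pi').$$
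Since $\rho(X)=\sum_ec_ex_e(\mathbf 1_X)$, the function $\hat\rho$ is submodular too.

Consequently, among the potentials vanishing on a set $Q$, the function $\Psi_S$ has a pointwise least minimizer $\pi_{S,Q}$. We write $\Psi_t$ and $\pi_{t,Q}$ when $S=\{t\}$.

**Lemma 7.**

(a) If $S'\subseteq S$ and $Q'\supseteq Q$, then $\pi_{S',Q'}\le\pi_{S,Q}$.

(b) If the support $B$ of $\pi_{S,Q}$ is nonempty, then $\hat\rho(B)<\kappa|S\cap B|$.

(c) Suppose every edge has $m^{o(1)}$ tails, and $\hat\rho(X)\ge\psi\,\mathrm{vol}(X)$ for all $X$ avoiding $Q+r$. Then all the potentials $\pi_{t,Q}$, $t\in S$, can be computed in total time $\hat O(m+\kappa|S|/\psi)$.

*Proof.* (a) Let $\pi=\pi_{S,Q}$ and $\pi'=\pi_{S',Q'}$. Then
$$\Psi_{S'}(\pi\wedge\pi')-\Psi_{S'}(\pi')\le\Psi_{S'}(\pi)-\Psi_{S'}(\pi\vee\pi')\le\Psi_S(\pi)-\Psi_S(\pi\vee\pi')\le0.$$
Since $\pi'$ is the least minimizer, $\pi'=\pi\wedge\pi'$.

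(b) Subtracting $\mathbf 1_B$ from $\pi$ increases no $x_e$. If $e$ enters $B$ by a tight arc, then $x_e(\pi)=\pi(h_e)$, and this drops by one. Hence
$$0>\Psi_S(\pi)-\Psi_S(\pi-\mathbf 1_B)\ge\hat\rho(B)-\kappa|S\cap B|.$$

(c) Replace $x_e$ by $\pi(h_e)-z_e$, with constraints $z_e\le\pi(h_e)$ and $z_e\le\pi(u)+\ell(u,e)$. Minimizing $\Psi_S$ becomes a linear problem over difference constraints. To obtain the least minimizer, scale $\Psi_S$ to be integral and minimize $(n\Delta+1)\Psi_S+\sum_v\pi(v)$.

Compute $\pi_{S,Q}$, split $S$ in half, and recurse. By (a), both subproblems may fix the potential to zero outside the parent's support $B$. They then have size $\hat O(\mathrm{vol}(B))$. By (b), $\mathrm{vol}(B)\le\kappa|S'|/\psi$ for a parent with terminal set $S'$. So each of the $O(\log m)$ recursion levels below the first has total size $\hat O(\kappa|S|/\psi)$. ∎

## 5. Repricing

Let $S\subseteq V-r$. Suppose we have potentials $\pi_t$, $t\in S$, whose *moats* $X_t=\mathrm{supp}(\pi_t)\cup\{t\}$ are pairwise disjoint. Put
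$$\pi=\sum_t\pi_t,\qquad R=\sum_t\pi_t(t),\qquad \bar x_e=\sum_tx_e(\pi_t).$$
Define a new pricing by
$$\begin{aligned}\ell'(u,e)&=\big(\ell(u,e)+\pi(u)-\pi(h_e)\big)^+&&(u\notin S),\\ \ell'(t,e)&=\big(\min_{u\in X_t}\ell(u,e)-\pi(h_e)\big)^+&&(t\in S).\end{aligned}\tag{2}$$
Thus $t$ becomes a tail of every edge that has a tail in $X_t$. The arcs $(v,o_v)$ stay tight forever. In particular, $\ell'(t,o_v)=0$ for all $v\in X_t$.

The first lemma shows that repricing makes trees cheaper by about $R$.

**Lemma 8.** For every tree $A$ of $\ell$, there is a tree $A'$ of $\ell'$ that uses only edges of $A$ and loops, with
$$\ell'(A')\le\ell(A)-R+\sum_{e\in A}\bar x_e.$$

*Proof.* Process the vertices $t\in S$ one at a time. Let $P_t$ be the path from $r$ to $t$ in the current tree, and make two changes.

- For each $v\in X_t$ not on $P_t$, *replace* its incoming arc by $(t,o_v)$.
- *Rehang* each arc not on $P_t$ that has tail in $X_t$ and head outside $X_t$, by changing its tail to $t$.

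The result is a tree, because $P_t$ is untouched and every changed arc starts at $t$. By disjointness, later steps leave the new loop arcs alone, and no arc is rehung twice.

The new loop arcs have price $0$. By (2), an unchanged arc $(u,e)$ has price at most
$$\ell(u,e)+\bar x_e+\pi(u)-\pi(h_e).$$
A rehung arc with original tail $u$ has price at most $\ell(u,e)+\bar x_e-\pi(h_e)$, because $u$ and $h_e$ do not share a moat.

Now sum the potential terms within one moat $X_t$. The heads in $X_t$ of arcs that were never replaced are exactly the vertices of $P_t\cap X_t$. Unchanged arcs with tail in $X_t$ lie on $P_t$, so their tails are distinct vertices of $(P_t\cap X_t)-t$. The sum is therefore at most $-\pi(t)$. ∎

For $H\subseteq E$, an *$H$-arc* is an arc of a loop or of an edge in $H$. Let $\mathrm{opt}_\ell(H)$ be the least price of a tree of $H$-arcs, or $\infty$ if there is none. The next lemma undoes a repricing at cost $R$.

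**Lemma 9.** Suppose each $t\in S$ reaches all of $X_t$ by $H$-arcs that are tight for $\ell$. Then $\mathrm{opt}_\ell(H)\le\mathrm{opt}_{\ell'}(H)+R$.

*Proof.* Take an optimal tree for $\ell'$. Repeatedly delete leaves lying in $\bigcup_t(X_t-t)$. Replace each remaining arc $(t,e)$ with $t\in S$ by an arc $(u,e)$ attaining the minimum in (2).

On passing from $\ell'$ to $\ell$, each such arc gains at most $\pi(h_e)$ in price. Every other arc $(u,e)$ gains at most $\pi(h_e)-\pi(u)$. In the pruned tree, each vertex of $\bigcup_t(X_t-t)$ is a head once and a tail at least once. So the total gain is at most $R$.

Add the tight $H$-arcs, at no cost. Whenever $t$ is reachable, so is all of $X_t$. By induction along the pruned tree, $r$ reaches all its vertices, including $S$. Hence $r$ also reaches the deleted vertices. These arcs therefore contain a tree of the required price. ∎

The last lemma shows that repricing connects the vertices of $S$. Let $\hat\rho'$ be the function $\hat\rho$ for the pricing $\ell'$.

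**Lemma 10.** Let $\kappa\le\lambda$ and $Q\cap S=\emptyset$. Suppose $\pi_t=\pi_{t,Q}$ and $\max\pi_t<\Delta$ for all $t\in S$. Let $Y$ avoid $Q+r$. Then $\hat\rho'(Y)\ge\min\{\kappa,\hat\rho(Y)\}$. If $Y$ meets $S$, then $\hat\rho'(Y)\ge\kappa$.

*Proof.* If $Y$ contains some $v\in X_t$ but not $t$, then the tight arc $(t,o_v)$ gives $\hat\rho'(Y)\ge\lambda$. So assume that $t\in Y$ whenever $Y$ meets $X_t$.

Suppose first that $Y$ misses $S$, and hence every moat. A tight arc $(u,e)$ entering $Y$ stays tight if $u$ is in no moat. If $u\in X_t$, then $(t,e)$ is tight for $\ell'$ and enters $Y$. So $\hat\rho'(Y)\ge\hat\rho(Y)$.

Now fix $s\in Y\cap S$. Put $S'=(Y\cap S)-s$ and $Y^+=Y\cup\bigcup_{t\in S'}X_t$. Define
$$a_e=x_e(\pi_s+\mathbf 1_{Y^+})-x_e(\pi_s),\qquad b_e=\sum_{t\in S'}\big(x_e(\pi_t-\mathbf 1_{X_t\setminus Y})-x_e(\pi_t)\big).$$
All the modified functions are potentials vanishing on $Q$. Adding the optimality inequalities for $\pi_s$ and for $\pi_t$, $t\in S'$, gives
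$$\sum_ec_e(a_e+b_e)+p(Y)\ge\kappa.$$
The numbers $a_e,b_e$ are integers and at most $1$, since only a moat containing $h_e$ contributes to $b_e$. It suffices to show that $a_e+b_e\le1$, with equality only if $e$ enters $Y$ by an arc tight for $\ell'$. Write $h=h_e$.

*Case $a_e=1$.* Then $h\in Y^+$, and some tail $u\notin Y^+$ satisfies $\ell(u,e)+\pi_s(u)\le\pi_s(h)$.

If $h\in X_t$ for some $t\in S'$, then $\pi_s(h)=0$, so $\ell(u,e)=0$. As $u\notin X_t$, we have $x_e(\sigma)=\sigma(h)$ for every potential $\sigma$ supported in $X_t$. Hence $b_e=0$ if $h\in Y$, and $b_e=-1$ otherwise. If $h$ is in no such moat, then $h\in Y$ and $b_e=0$. So $a_e+b_e\le1$, with equality only when $h\in Y$.

Suppose $h\in Y$. If $u\in X_t$ for some $t\ne s$, then $t\notin Y$ and $\ell'(t,e)=0$. Otherwise $\pi(u)=\pi_s(u)$, and $\ell'(u,e)=0$. Either way, a tight arc of $e$ enters $Y$.

*Case $a_e\le0$ and $b_e=1$.* For some $t\in S'$ we have $h\in X_t\cap Y$, and some tail $u\in X_t\setminus Y$ satisfies $\ell(u,e)+\pi_t(u)\le\pi_t(h)$. Then $\ell'(u,e)=0$, and this arc enters $Y$.

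In all other cases $a_e+b_e\le0$. ∎

## 6. Proof of Theorem 3

Set
$$\bar\kappa=\delta\lambda,\qquad \Lambda=\lceil\log_2n\rceil+1,\qquad q=32\Lambda\Gamma,$$
$$J=\lceil2q^2\ln n\rceil+1,\qquad \eta=\frac{\bar\kappa}{4\Lambda J},\qquad \Delta=\lceil2\Phi\rceil+1.$$

We maintain a pricing, terminals $U$, auxiliary capacities $p$, and a threshold $\kappa\in[\bar\kappa/2,\bar\kappa]$. Let $\Sigma$ be the sum of the values $R$ over all repricings so far. There are two invariants.

**(I)** Every nonempty $Y$ avoiding $U+r$ has $\hat\rho(Y)\ge\kappa$.

**(II)** Some random tree of the current pricing uses each edge $e$ with probability at most $c_e/\lambda$, and has expected price at most $\Phi-(1-\delta)\Sigma$.

Initially $U=V-r$, $p=0$ and $\kappa=\bar\kappa$. Invariant (I) is vacuous, and (II) follows from Edmonds' theorem. The random tree is used only in the analysis.

### A phase

We run phases until a phase ends with $U=\emptyset$. A phase starts with $U_0=U$ and sets
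$$p_v=\frac{\bar\kappa}{q}\Big(\mathbf 1_{U_0}(v)+|U_0|\frac{\mathrm{vol}(\{v\})}{\mathrm{vol}(V-r)}\Big).$$
Then $p(V-r)=2\bar\kappa|U_0|/q$, and
$$\hat\rho(X)<\bar\kappa\quad\Longrightarrow\quad|X\cap U_0|<q.\tag{3}$$

While $U\ne\emptyset$, perform the following *round*.

1. Decrease $\kappa$ by $\eta$.
2. Compute $M_t=\mathrm{supp}(\pi_{t,\emptyset})$ for all $t\in U$. Choose $S_0\subseteq U$ with $|S_0|\ge|U|/(2q)$ and $M_t\cap S_0\subseteq\{t\}$ for all $t\in S_0$.
3. Put $Q=U\setminus S_0$. Compute $\pi_t=\pi_{t,Q}$ and $X_t=\mathrm{supp}(\pi_t)\cup\{t\}$ for $t\in S_0$. Let $S$ contain one $t$ from each connected component of the intersection graph of these sets.
4. For each $t\in S$, prepare the sampler of Lemma 6 for the tight arcs inside $X_t$, with root $t$.
5. Reprice by (2), using $(\pi_t)_{t\in S}$. Remove $S$ from $U$.

When $U$ is empty, the tight network with the auxiliary edges is $\kappa$-connected by (I). Apply Lemma 5 to it with $w=4\Lambda\Gamma p$, obtaining $T$. End the phase by setting $U=T$ and $p=0$, and decreasing $\kappa$ by $\bar\kappa/(4\Lambda)$.

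### Correctness of a round

After step 1, every nonempty set avoiding $U+r$ has $\hat\rho\ge\kappa+\eta$.

**Step 2 is possible.** By Lemma 7(b) and (3), each $M_t$ contains fewer than $q$ terminals. Join distinct $t,t'\in U$ if $t'\in M_t$ or $t\in M_{t'}$. This graph has average degree at most $2q-2$. The minimum-degree greedy algorithm finds an independent set of size at least $|U|/(2q)$.

**Many terminals are removed.** Lemma 7(a) and the choice of $Q$ give $X_t\cap U=\{t\}$. If $\pi_t=0$, then $X_t=\{t\}$ is isolated in the intersection graph. Otherwise $\hat\rho(X_t)<\kappa$ by Lemma 7(b).

Build the union of a component with several members by adding one set at a time, each meeting the previous union $Z$. The intersection $Z\cap X_t$ is nonempty and avoids $U$. Hence
$$\hat\rho(Z\cup X_t)\le\hat\rho(Z)+\hat\rho(X_t)-\hat\rho(Z\cap X_t)<\hat\rho(Z).$$
The whole union thus has $\hat\rho<\kappa$. By (3), the component has fewer than $q$ members. So $|S|\ge|U|/(2q^2)$, and a phase has at most $J$ rounds.

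**The networks in step 4 are $\eta$-connected.** A nonempty $Y\subseteq X_t-t$ avoids $U$, so $\hat\rho(Y)\ge\kappa+\eta$. Auxiliary edges and edges with a tight tail outside $X_t$ account for at most $\hat\rho(X_t)<\kappa$ of this. The rest enters $Y$ from inside $X_t$.

**Invariant (II) is preserved.** Since $\Psi_t(\pi_t)\le\Psi_t(0)=0$,
$$\sum_ec_ex_e(\pi_t)\le\delta\lambda\,\pi_t(t).\tag{4}$$
Apply Lemma 8 to the random tree. By (4), its expected price drops by at least $(1-\delta)R$. Original edges are used no more often than before, and the bound $c_e/\lambda=1$ for loops is trivial.

**Invariant (I) is preserved.** We first check that $\max\pi_t<\Delta$. Truncating $\pi_t$ at the value $\pi_t(t)$ does not increase $\Psi_t$, so $\max\pi_t=\pi_t(t)$. Every arc satisfies
$$\pi_t(h_e)-\pi_t(u)\le\ell(u,e)+x_e(\pi_t).$$
Sum this along the path to $t$ in the random tree, before repricing, and take expectations. By (II) and (4), $\pi_t(t)\le\Phi+\delta\pi_t(t)$. Thus $\pi_t(t)\le2\Phi<\Delta$.

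Now let $Y$ be nonempty and avoid $(U\setminus S)+r$. Then $Y$ avoids $Q$, and it either meets $S$ or avoids $U$. In both cases Lemma 10 gives $\hat\rho'(Y)\ge\kappa$.

### Correctness of a phase

Lemma 5 gives
$$|T|\le\frac{4\Lambda\Gamma\cdot2\bar\kappa|U_0|/q}{\bar\kappa/2}=\frac{|U_0|}{2}.$$
For nonempty $Y$ avoiding $T+r$, it also gives $p(Y)\le\hat\rho(Y)/(4\Lambda)$. Hence $\rho(Y)\ge\kappa-\bar\kappa/(4\Lambda)$, and (I) survives the end of the phase.

There are at most $\Lambda$ phases. Each lowers $\kappa$ by at most $J\eta+\bar\kappa/(4\Lambda)=\bar\kappa/(2\Lambda)$. So $\kappa\ge\bar\kappa/2$ throughout.

### Running time

There are at most $\Lambda J=m^{o(1)}$ rounds. Prices grow by at most $\Delta$ per round, so they stay polynomially bounded.

We claim that each edge gains at most one tail per round. For the proof, maintain a partition of $V$ into groups, initially singletons, with two properties:

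- All tails of any edge lie in one group.
- Every group other than $\{r\}$ has a leader $z$ such that $(z,o_v)$ is tight for all its members $v$.

A moat with $\pi_t\ne0$ has $\rho(X_t)<\lambda$, so it contains the leader of every group it meets. Thus each group meets at most one such moat with $t\in S$. Moats with $\pi_t=0$ add no tails. This gives the claim for the round. To restore the two properties, merge the groups meeting each nonzero moat $X_t$, and make $t$ their leader.

Lemma 7(c) now applies with $\psi=\bar\kappa|U_0|/(2qm)$. It computes the potentials of steps 2 and 3 in time $\hat O(qm)=\hat O(m)$. Their supports have total size $\hat O(m)$, and the moats in step 4 are disjoint. The total preprocessing time is therefore $\hat O(m)$.

### Sampling

At the end, the tight network is $\bar\kappa/2$-connected. Prepare the sampler of Lemma 6 for it as well.

To draw a tree, run all the prepared samplers. Let $H$ be the set of original edges they return. Output a minimum-cost arborescence $A$ of $(V,H)$ under the original costs. The moats of a round are disjoint, so this takes time $\hat O(n)$, and
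$$\Pr[e\in H]\le(\Lambda J+1)\,\hat O(c_e/\eta)=\hat O\big(c_e/(\delta\lambda)\big).$$

For the final pricing, $\mathrm{opt}(H)=0$. The hypothesis of Lemma 9 holds in every round, by step 4. Applying that lemma backwards through the rounds shows that $A$ exists and $\ell(A)\le\Sigma$. Prices are nonnegative, so (II) gives $\Sigma\le\Phi/(1-\delta)$. ∎

## 7. Proof of Theorem 1

Compute $\lambda$ by Theorem 2 or [FLSW26]. We use width-bounded multiplicative weights [PST95].

Take $\delta=\Theta(\varepsilon)$ sufficiently small. Choose $\omega=\hat O(1/\delta)$ so that Theorem 3 gives $\Pr[e\in A]\le\omega c_e/\lambda$, and so that $\omega$ is at least a large multiple of $\log m$. Run $I=\lceil2\omega\delta^{-2}\ln m\rceil$ iterations.

In each iteration, let $G_e$ be the number of trees drawn so far that contain $e$, divided by $c_e$. Put
$$y_e=\exp\big(\delta G_e/(2\omega)\big),\qquad W=\sum_ey_e,\qquad D=c(E)/\delta.$$
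Choose integer costs with $0\le\ell_e-Dy_e/(c_eW)\le2$. This needs only $O(\log m)$ bits of precision, and it gives $\sum_ec_e\ell_e\le(1+2\delta)D$. Draw $\lambda$ trees using Theorem 3.

Let $g_e$ be the resulting increase of $G_e$. Since $c_e\ge1$, a Chernoff bound gives $g_e\le2\omega$ for all edges and iterations, with high probability. The cost guarantee gives
$$\sum_e\frac{y_e}{W}\,g_e\le\frac1D\sum_{A\text{ drawn in this iteration}}\ell(A)\le\beta:=\frac{1+2\delta}{1-\delta}.$$

For $0\le z\le\delta$ we have $\exp(z)\le1+(1+\delta)z$. So $W$ grows by a factor of at most $\exp((1+\delta)\delta\beta/(2\omega))$ per iteration. Initially $W\le m$. At the end,
$$G_e\le\frac{2\omega\ln m}{\delta}+(1+\delta)\beta I\le(1+O(\delta))I.$$

A uniformly random one of the $I\lambda$ trees therefore contains $e$ with probability at most $(1+O(\delta))c_e/\lambda$. Sample $b\lambda$ of them independently, with $b=\Theta(\varepsilon^{-2}\log m)$. Another Chernoff bound gives the claimed loads. The total time is $I\cdot\hat O(m+n\lambda)=\hat O((m+n\lambda)/\varepsilon^3)$. ∎

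## 8. Proof of Theorem 2

A global minimum cut is the better of the minimum rooted cuts of $G$ and its reverse. A graph search detects $\lambda=0$. Otherwise, try every power of two $\kappa\le c(E)$, abort runs that fail or exceed the time bound, and return the best cut found. It suffices to analyze the run with $\kappa\le\lambda<2\kappa$.

Let $T_0=V-r$. For $j=1,\dots,\lceil\log_2m\rceil+2$, obtain $T_j$ from Lemma 5 with $w(v)=2^{-j}\kappa\,\mathrm{vol}(\{v\})$. Then $|T_j|\le2m/2^j$, and the last set is empty. Every $X$ avoiding $T_j+r$ satisfies
$$\rho(X)\ge\psi_j\,\mathrm{vol}(X),\qquad\psi_j=\kappa/(2^j\Gamma).$$
So we have the conditioning that shrink-wrapping needs without adding any auxiliary edges.

For each $j\ge1$ apply Lemma 7(c) with all prices $0$, $p=0$, $\Delta=1$, threshold $2\kappa$, $Q=T_j$ and $S=T_{j-1}\setminus T_j$. Loops play no role here. Every subproblem is an ordinary minimum cut, so this takes deterministic time $\hat O(m+\kappa|T_{j-1}|/\psi_j)=\hat O(m)$.

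Let $X^*$ be the sink side of a minimum rooted cut. Let $j$ be the first index with $X^*\cap T_j=\emptyset$. Then $X^*$ contains some $t\in T_{j-1}\setminus T_j$. The support of $\pi_{t,T_j}$ minimizes $\rho(X)-2\kappa\mathbf 1_X(t)$ over the sets avoiding $T_j+r$. The set $X^*$ attains the value $\lambda-2\kappa<0$. Hence that support contains $t$ and has in-capacity $\lambda$. ∎

## 9. Proof of Lemma 4

Call an $N$-vertex digraph an *expander* if every vertex set $Z$ has at least $N^{-o(1)}\min\{|Z|,N-|Z|\}$ outgoing edges. We use two deterministic results of Bernstein, Probst Gutenberg and Saranurak [BPS20].

- **Directed cut-matching game.** In each round, a cut player names disjoint vertex sets $A,B$ of equal size. It then receives arbitrary perfect matchings directed from $A$ to $B$ and from $B$ to $A$. There is a cut player, taking time $N^{1+o(1)}$ per round, for which the union of the matchings is an expander after $O(\log N)$ rounds.
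- **Directed expander pruning.** If $k$ edges are deleted from this expander, one can find in time $N^{1+o(1)}$ a set of at most $kN^{o(1)}$ vertices whose removal leaves an expander, with a weaker $o(1)$ term.

Let $E_1$ be the set of all edges. From $E_i$ we construct $E_{i+1}$ with $c(E_{i+1})\le c(E_i)/2$. The level of $e$ is the last $i$ with $e\in E_i$, so $L=O(\log m)$.

We split the vertex set recursively, using parameters $\theta=m^{-o(1)}$ and $K=m^{o(1)}$ fixed below. For a piece $P$, let $m_P$ be the number of edges with head in $P$. Let $w_P$ be the capacity of those among them that lie in $E_i$. If $w_P=0$, the piece is final.

Otherwise put $u=w_P/m_P$. Place $\lceil c_e/u\rceil$ *markers* at the head of each $e\in E_i$ with head in $P$. Their number $N$ lies in $[m_P,2m_P]$.

Play the game on the markers; a single marker is already an expander. Seek each matching by an integral maximum flow in the subgraph induced by $P$, with capacities $\lfloor Kc_e/u\rfloor$. Dynamic trees [ST83] extract the matched pairs in near-linear time.

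**If some flow leaves more than $\theta N$ markers of each side unmatched,** its minimum cut has more than $\theta N$ markers on each side. The edges of the piece from the source side to the sink side have capacity at most $(u/K)(N+m_P)\le3w_P/K$. Put these edges in $E_{i+1}$ and recurse on both sides.

Each side holds at least a $\theta/2$ fraction of $w_P$ or of $m_P$. So the product $w_Pm_P$ shrinks by a factor $1-\theta/2$ in both recursive calls, and the depth is $O(\theta^{-1}\log m)$. Choose $K=\Theta(\theta^{-1}\log m)$ so that all cut edges together have capacity at most $c(E_i)/4$.

**Otherwise,** complete each matching with at most $\theta N$ fake edges. When the game ends, delete the fake edges and prune. Choose $\theta=m^{-o(1)}$ so that at most $N/16$ markers are pruned. The piece is now final.

Call an edge of $E_i$ with head in $P$ *good* if at least half its markers survive. The other such edges have capacity at most $2uN/16\le w_P/4$. Put them in $E_{i+1}$. Altogether $c(E_{i+1})\le c(E_i)/2$, and the running time is almost linear.

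It remains to prove the inequality. Fix $X$ and a final piece $P$. Let $g(Z)$ be the capacity of the good edges with head in $Z$, and let $\mathrm{out}_P(X)$ be the capacity from $P\cap X$ to $P\setminus X$.

The surviving markers form an expander whose edges are routed by $O(\log m)$ flows. At most $O(K\log m)\,\mathrm{out}_P(X)/u$ of its edges leave $X$. Every $Z\subseteq P$ holds at least $g(Z)/(2u)$ surviving markers. Expansion therefore gives
$$\min\{g(P\cap X),\,g(P\setminus X)\}\le m^{o(1)}\,\mathrm{out}_P(X).$$

All cut edges have level above $i$, so each level-$i$ cluster lies within a final piece. All level-$i$ edges are good. Hence the left side bounds the sum of $\min\{d_C(X),d_C(V\setminus X)\}$ over the level-$i$ clusters $C\subseteq P$. Summing over pieces and levels proves the lemma. ∎
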